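\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\proofend}{\hfill~$\square$}
\newenvironment{bbox}[1]{\par\medskip\noindent{\bf #1.}\ \it}{\par\medskip}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\pd}[1]{\boldsymbol{\delta}^1_{#1}}
\newcommand{\bS}[1]{\boldsymbol{\Sigma}^1_{#1}}
\newcommand{\bP}[1]{\boldsymbol{\Pi}^1_{#1}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\rest}{\restriction}

\title{The third projective ordinal can be $\omega_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Assuming large cardinals we force over $L(\R)$, adding no reals, to obtain a model of
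ZFC in which $\pd2<\pd3=\omega_2$. So even when $L(\R)$ satisfies determinacy, an
effective failure of the continuum hypothesis need not show itself at the second
projective level. The proof uses the alternating genericity iterations of Neeman and
Zapletal to amalgamate forcing conditions.
\end{abstract}

\section{Introduction}

The projective ordinal $\pd n$ is the supremum of the lengths of the
$\boldsymbol\Delta^1_n$ prewellorderings of the reals, and $\Theta$ is the corresponding
supremum for prewellorderings in $L(\R)$. If $L(\R)$ satisfies AD then these ordinals are
cardinals there. For instance $\pd2$ is its $\omega_2$, and $\pd3$ is its
$\aleph_{\omega+1}$. It is an old problem to determine where they can lie among the
cardinals of a surrounding model of ZFC; see the introduction to \cite{KLZ}. When
$\Theta>\omega_2$ some prewellordering in $L(\R)$ has $\aleph_2$ classes, and the
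continuum hypothesis fails effectively.

One way for this to happen is known. Steel and Van Wesep \cite{SVW} forced
$\pd2=\omega_2$ over a model of determinacy. Woodin \cite{W} obtained the same equality in
his $\PP_{\max}$ extensions, and derived it from saturation of the nonstationary ideal
together with a measurable cardinal. Single forcing notions which increase $\pd2$ were
found later \cite{KLZ,CS,DV}. In every model known to us in which $AD^{L(\R)}$ holds and
$\Theta>\omega_2$, it is already true that $\pd2=\omega_2$. Must this be so, or can
$\omega_2$ be a higher projective ordinal? Friedman and Woodin \cite{FW} obtained
$\pd3=\omega_2$ in a universe where every set has a sharp, but they use the least inner
model closed under sharps, far below projective determinacy. With determinacy the question
has, as far as we know, remained open. The next two Theorems answer it. Throughout the
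paper we assume that there is a proper class of Woodin cardinals.

\begin{theorem}[Collapsing Theorem]
\label{collapsing}
There is a countably closed forcing notion $\PP\in L(\R)$ with the following property. If
$G$ is $\PP$-generic then, in $L(\R)[G]$, every ordinal below $\pd3$ has cardinality at
most $\omega_1$, and $\pd3$ has cofinality greater than $\omega_1$.
\end{theorem}

\begin{theorem}[Choice Theorem]
\label{choice}
$L(\R)[G]$ satisfies $DC_{\omega_1}$. It has a generic extension, with the same reals,
which satisfies
$$ZFC\;+\;AD^{L(\R)}\;+\;\pd2<\pd3=\omega_2.$$
\end{theorem}

In the last model every $\bS3$ set is a union of $\aleph_1$ Borel sets, since it is
$\lambda$-Suslin for some $\lambda<\pd3$. By boundedness a complete $\bP3$ set is not such
a union. We do not settle the well known question whether $\Theta$ can exceed $\omega_3$.
Note also that our model is an extension of $L(\R)$, and does not retain the large
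cardinals of $V$.

Proper forcing over a model of ZFC with large cardinals cannot move the projective
ordinals. This is due to Foreman and Magidor \cite{FM}, and was strengthened by Neeman and
Zapletal \cite{NZ}, whose proof supplies our main idea. They alternate genericity
iterations along $\omega$ Woodin cardinals, keeping each step inside the ground model. The
result is one iterate over which two different sets of reals are generic, and so the two
sets code the same ordinals. We run this construction inside a countable model, at cardinals
$\delta$ which are only assumed to be Woodin in $L(V_\delta)$. Such cardinals suffice to
match the ordinals coded by sharps. But their iteration strategies are so simple that the
reals generic over the iterates form only a $\bS3$ set. The first fact collapses everything
below $\pd3$, and the second preserves $\pd3$.

Several other ingredients are borrowed. Countable iterable models as conditions, and their
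use in proving $DC_{\omega_1}$, come from Woodin's $\PP_{\max}$. The division of a
condition into a stem and a promise is as in Prikry forcing. The extender algebra and the
use of cardinals which are only locally Woodin are due to Woodin, and Hjorth \cite{Hj} used
the extender algebra to study ordinals below $\pd3$. The shift maps on uniform
indiscernibles go back to Martin and Solovay \cite{MSo}.

Section \ref{sec.collapsing} defines $\PP$ and proves the Collapsing Theorem. Section
\ref{sec.choice} proves the Choice Theorem. The facts we need about indiscernibles and
iteration trees are quoted as black boxes where they are first used. They are variants of
standard results, and the Appendix gives proofs or references.

\section{The Collapsing Theorem}
\label{sec.collapsing}

Let $u_1=\omega_1<u_2<\cdots$ be the uniform indiscernibles and $u_\omega$ their supremum.
Every ordinal below $u_{n+1}$ has the form $\tau^{L[x]}(u_1,\dots,u_n)$ for a real $x$ and
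a term $\tau$. In $L(\R)$ the ordinal $\pd3$ is the successor of $u_\omega$; see \cite{Ke}.
Our plan is to cover $u_\omega$ by $\omega_1$ countable sets. A condition will list
countably many of them, and will promise that all later ones are computed by iterates of a
given countable model.

We first describe the countable sets. For $k\geq1$ let $j_k\colon u_\omega\to u_\omega$ be
the shift map, which sends $\tau^{L[x]}(u_1,\dots,u_n)$ to the value of the same term with
$u_m$ replaced by $u_{m+1}$ for all $m\geq k$. For a countable transitive set $a$ let
$\tr(a)$ be the set of ordinals definable in $L(a)$ from members of $a\cup\{a\}$ and
finitely many of the $u_n$. It is a countable subset of $u_\omega$, closed under the
shifts. Every ordinal below $u_\omega$ belongs to some $\tr(a)$. A {\em trace} is the union
of an increasing $\omega$-sequence of such sets. The {\em type} of a trace $\sigma$ is the
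copy of the structure $(\sigma,<,j_1,j_2,\dots)$ on the order type of $\sigma$. Unlike the
trace, the type is hereditarily countable.

\begin{bbox}{Type Lemma}
Distinct traces have distinct types.
\end{bbox}

The next Lemma is the reason why a genericity iteration matches ordinals.

\begin{lemma}
\label{generic}
Let $a,b$ be countable transitive sets. Let $g$ be generic over $L(a)$ for a forcing notion
$\mathbb Q\subseteq a$, and suppose that a real $x\in L(a)[g]$ codes $b$. Then
$\tr(b)\subseteq\tr(a)$.
\end{lemma}

\proof Any $\xi\in\tr(b)$ is definable in $L[x]$ from $x$ and some of the $u_n$. Fix a name
$\dot x\subseteq\omega\times a$ for $x$, and a condition $p\in g$ forcing that this
definition gives $\xi$. Then $\xi$ is definable in $L(a)$ from $\mathbb Q$, $\dot x$, $p$
and the $u_n$. Since $a^\sharp$ exists, $\mathbb Q$ and $\dot x$ are themselves definable
in $L(a)$ from members of $a\cup\{a\}$ and the $u_n$. \proofend(Lemma \ref{generic})

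\vspace{0.1in}
Next we describe the models. Call $\delta$ {\em locally Woodin} if it is Woodin in
$L(V_\delta)$. Call a transitive model of ZFC {\em correct} if it contains the true sharp
of each of its elements. Set generic extensions of correct models are correct. A
{\em candidate} is a countable correct model $N$ with a distinguished normal measure, whose
critical point $\mu^N$ is a limit of locally Woodin cardinals of $N$.

Let $\eta<\mu^N$ and let $\delta$ be the least locally Woodin cardinal of $N$ above $\eta$.
A {\em window tree above $\eta$} is a normal iteration tree on $N$ which uses only
extenders from the images of $V^N_\delta$, with critical points above $\eta$. As usual, the
strength of each extender is to equal its length and be inaccessible in its model. Suppose
that such a tree has limit length and correct models, and let $C$ be the union of the rank
initial segments on which its models eventually agree. A cofinal branch is {\em guided} if
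its limit model has the true $C^\sharp$ in its wellfounded part and regards it as the sharp
of $C$. In particular a branch with a correct limit model is guided.

\begin{bbox}{Branch Lemma}
Such a tree has at most one guided branch. This branch, if it exists, belongs to every
correct model which contains the tree.
\end{bbox}

An {\em iteration} of a candidate is a countable sequence of models with direct limits at
limit stages. Each successor model is either the ultrapower of the previous one by its
distinguished measure, or the last model of a countable window tree on it. All models which
occur, including those inside the trees, must be correct. The last model is an
{\em iterate}. A candidate is {\em good} if the process never breaks down. That is, the
ultrapowers and the direct limits of iterations which arise are always correct, and the
window trees of limit length which arise always have a cofinal branch with a correct model.
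Iterates of good models are good. Correctness is a $\Pi^1_2$ property of a code, so the set
of codes for iterations is $\Pi^1_2$ and goodness is projective.

\begin{bbox}{Capturing Lemma}
Every relation on $\R$ which belongs to $L(\R)$ can be uniformized by a universally Baire
function. Let $F\colon\R\to\R$ be universally Baire and let $z$ be a real. Then there is a
good $N$, with $z\in N$, which captures $F$ in the following sense.
\begin{itemize}
\item If $K$ is an iterate of $N$ and $g$ is generic over $K$ for a forcing notion of size
at most $\mu^K$, then $K[g]$ is closed under $F$ and $F\cap K[g]\in K[g]$.
\item Let $F^N$ be the restriction of $F$ to the reals which lie in such models $K[g]$.
Then $F^N$ is $\bS3$.
\end{itemize}
\end{bbox}

In particular each hereditarily countable set belongs to $\HC^N$ for some good $N$.

Let $N$ be a candidate. For $\eta<\mu^N$ let $\lambda^N(\eta)$ be the supremum of the first
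$\omega$ locally Woodin cardinals of $N$ above $\eta$. Let $D^N$ be the set of all these
ordinals. For $\lambda\in D^N$ put
$$\sigma^N_\lambda=\bigcup_{\alpha<\lambda}\tr(V_\alpha^N),\qquad\quad
t^N(\lambda)=\mbox{the type of $\sigma^N_\lambda$}.$$
The order between two elements of $\sigma^N_\lambda$, and the action of the shifts, can be
read from the sharps of the sets $V^N_\alpha$. So $t^N\in N$, and $t^N(\lambda)$ is a
structure on an ordinal below $(\lambda^+)^N$.

A {\em stem} is a triple $s=(\gamma,t,h)$ where $\gamma<\omega_1$, called the height of $s$;
$t$ is a partial function on $\gamma$ whose values are types on ordinals below $\gamma$;
and $h$ assigns to each nonzero $\beta\leq\gamma$ a surjection
$h(\beta)\colon\omega\to\beta$. For an interval $I$ we view $h\rest I$ as a filter on
$\col(\omega,I)$, the finite support product of the collapses of the ordinals in $I$. Stems
are ordered by end extension, and decorations on $s$ are inherited by $\gamma$, $t$ and
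$h$. We say that $N$ {\em computes $s'$ over $s$} if $N$ is good, $s\in\HC^N$, and either
$s'=s$, or else $s'$ extends $s$ and
\begin{itemize}
\item[a.] $\gamma'=\mu^N$;
\item[b.] $t'=t\cup t^N$; and
\item[c.] $h'\rest(\gamma,\gamma']$ is generic over $N$.
\end{itemize}
In either case $s'$ is hereditarily countable in $N[h'\rest(\gamma,\gamma']]$.

The conditions of $\PP$ are the pairs $(s,N)$ with $N$ good and $s\in\HC^N$ a stem. Put
$(s',N')\leq(s,N)$ if the two are equal, or if some iterate of $N$ computes $s'$ over $s$
and belongs to $\HC^{N'}$. We call such an iterate a {\em witness}. Clearly $\PP\in L(\R)$.

It is not obvious that this relation is transitive. The model $N'$ may contain reals which
are not generic over any iterate of $N$. The point is that $N$ need only reproduce the
traces of $N'$, and this it can do.

\begin{lemma}
\label{dovetail}
Suppose that $K$ computes $s''$ over $s_0$, and $s''\neq s_0$. Let $s'$ be either $s_0$, or
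the restriction of $s''$ to a limit point $\gamma'<\gamma''$ of $D^K$. Put
$M=K[h''\rest(\gamma_0,\gamma']]$. Suppose that $N\in\HC^M$ computes $s'$ over $s$. Then
$M$ contains an iteration of $N$, with all critical points at least $\gamma'$, whose last
model computes $s''$ over $s$.
\end{lemma}

We postpone the proof, and first use the Lemma to establish the Theorem.

\begin{claim}
\label{basic}
\begin{enumerate}
\item The relation $\leq$ is transitive.
\item Any two conditions with the same stem are compatible.
\item For each countable transitive $a$ and each $\alpha<\omega_1$, densely many conditions
have height above $\alpha$ and list the type of a trace which includes $\tr(a)$.
\item $\PP$ is countably closed.
\end{enumerate}
\end{claim}

\proof For (1), let $N^*$ witness $(s',N')\leq(s,N)$ and let $K$ witness
$(s'',N'')\leq(s',N')$. Then $N^*\in\HC^{N'}=\HC^K$ and $K\in\HC^{N''}$. If $s''=s'$ then
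$N^*$ witnesses $(s'',N'')\leq(s,N)$. Otherwise Lemma \ref{dovetail}, with $s_0=s'$, gives
an iterate of $N^*$ in $K$ which does.

For (2), note that $(s,N')\leq(s,N)$ whenever $N'$ is good and $N\in\HC^{N'}$. For (3),
given $(s,N)$ choose a good $N'$ with $N,a,\alpha\in\HC^{N'}$. Any generic over $N'$ for
$\col(\omega,(\gamma,\mu^{N'}])$ gives a stem $s'$ which $N'$ computes over $s$. Complete
$s'$ to a condition by a good model in which $s'$ and $N'$ are countable.

For (4), let $p_n=(s_n,N_n)$ be a descending sequence. If the stems are eventually
constant, argue as for (2). So assume that the heights $\gamma_n$ strictly increase, and
let $\gamma$ be their supremum. Fix $n$. We find iterates $N_n^k\in\HC^{N_k}$ of $N_n$, for
$k>n$, such that $N_n^k$ computes $s_k$ over $s_n$. Let $N_n^{n+1}$ witness
$p_{n+1}\leq p_n$. Given $N_n^k$, apply Lemma \ref{dovetail} to it, with $K$ a witness for
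$p_{k+1}\leq p_k$ and with $s_0=s'=s_k$. This gives $N_n^{k+1}$.

The map from $N_n^k$ to $N_n^{k+1}$ is the identity on $V_{\gamma_k}$ and sends $\gamma_k$
to $\gamma_{k+1}$. So the direct limit $N_n^\omega$ is an iterate of $N_n$ whose
distinguished measure is on $\gamma$, and whose $V_\gamma$ is the union of the sets
$V_{\gamma_k}^{N_n^k}$. Put $t=\bigcup_kt_k$ and $h=\bigcup_kh_k$. Then
$t=t_n\cup t^{N_n^\omega}$. Each maximal antichain of $\col(\omega,(\gamma_n,\gamma))$ in
$N_n^\omega$ has size less than $\gamma$. It therefore lies in some $N_n^k$ and is met by
$h_k$. Thus $h\rest(\gamma_n,\gamma)$ is generic over $N_n^\omega$.

Finally choose $h(\gamma)\colon\omega\to\gamma$ generic over each of the countably many
models $N_n^\omega[h\rest(\gamma_n,\gamma)]$. Then $N_n^\omega$ computes $s=(\gamma,t,h)$
over $s_n$, for every $n$. If $s$ and all the $N_n^\omega$ are countable in a good $N$,
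then $(s,N)$ is a lower bound. \proofend(Claim \ref{basic})

\vspace{0.1in}
Let $G$ be $\PP$-generic over $V$. No reals are added, so $\omega_1$, $L(\R)$ and the
projective ordinals are unchanged. The stems in $G$ give an $\omega_1$-sequence of types.
By the Type Lemma these determine, in $L(\R)[G]$, an $\omega_1$-sequence of countable sets
of ordinals. By Claim \ref{basic}(3) their union is $u_\omega$. So $u_\omega$, and with it
every ordinal below $\pd3$, has cardinality at most $\omega_1$ in $L(\R)[G]$.

Now suppose that $p_0=(s_0,N_0)$ forces over $L(\R)$ that $\dot f\colon\omega_1\to\pd3$.
Fix a complete $\bP3$ set $P$ and a $\bP3$ norm $\varphi$ from $P$ onto $\pd3$. Recall that
$\varphi$ is bounded on each $\bS3$ subset of $P$; see \cite{Ke}. By Claim \ref{basic}(2),
for each stem $s$ and each $\alpha<\omega_1$ there is at most one $\beta$ such that some
condition with stem $s$ forces $\dot f(\alpha)=\beta$. Choose a universally Baire
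$F\colon\R\to P$ such that $\varphi(F(c))=\beta$ whenever $c$ codes $(s,\alpha)$ and this
$\beta$ exists. Let $N$ capture $F$, with $N_0\in\HC^N$. Then $p=(s_0,N)$ is below $p_0$.
The range of $F^N$ is a $\bS3$ subset of $P$, so $\varphi$ is bounded on it by some
$\beta^*<\pd3$.

Suppose that $q\leq p$ forces $\dot f(\alpha)=\beta$. We may assume that its stem $s$ has
height $\gamma>\max(\alpha,\gamma_0)$. Let $K$ witness $q\leq p$. Then
$K[h\rest(\gamma_0,\gamma]]$ contains a code $c$ for $(s,\alpha)$. So
$\beta=\varphi(F^N(c))<\beta^*$. Hence $p$ forces that $\dot f$ is bounded, as the Theorem
requires.

\vspace{0.1in}
We still owe the proof of Lemma \ref{dovetail}. It rests on the following result, which is
proved in the Appendix of \cite{NZ}.

\begin{bbox}{Woodin's second genericity iteration}
Let $N$ be a transitive model of size at most $\kappa$, and let $\eta<\delta$ be ordinals
of $N$. Fix an iteration strategy for normal trees on $N$, of length up to $\kappa^++1$,
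which use extenders from $V^N_\delta$ and its images with critical points above $\eta$. Let
$\mathbb A$ be a forcing notion of size at most $\kappa$, and $\dot x$ a name for a real.
Then some tree by the strategy, of length less than $\kappa^+$, gives a map
$i\colon N\to N^*$ such that $\mathbb A$ forces $\dot x$ to satisfy the axioms of the
extender algebra of $a=V^{N^*}_{i(\delta)}$ above $\eta$.

If $i(\delta)$ is Woodin in $L(a)$, then each real which satisfies these axioms is generic
over $L(a)$ for the algebra. The algebra can be taken to be a subset of $a$, and it leaves
$i(\delta)$ uncountable.
\end{bbox}

We work in $M$, which is correct. Every window tree in $M$ is countable in $V$. By the
Branch Lemma and the goodness of $N$, choosing guided branches is therefore an iteration
strategy in $M$, and everything we build with it is an iteration in the sense of $V$.

Put $\mu=\gamma''=\mu^K$, a regular cardinal of $M$. Let
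$\langle\lambda_\xi\mid\xi<\mu\rangle$ enumerate the elements of $D^K$ above $\gamma'$.
Each is a strong limit cardinal of cofinality $\omega$ in $M$. Put
$\eta_\xi=\sup(\{\gamma'\}\cup\{\lambda_\zeta\mid\zeta<\xi\})$. We construct iterates
$N_\xi$ for $\xi\leq\mu$, starting with $N_0=N$ and taking direct limits at limits, so that
\begin{itemize}
\item[i.] $|N_\xi|\leq|\eta_\xi|+\aleph_0$ and $\eta_\xi\leq\mu^{N_\xi}$;
\item[ii.] the critical points used between $N_\xi$ and $N_{\xi+1}$ are at least
$\eta_\xi$, and $\eta_\xi$ itself is used only if $\eta_\xi=\mu^{N_\xi}$; and
\item[iii.] $\lambda^{N_{\xi+1}}(\eta_\xi)=\lambda_\xi$ and
$\sigma^{N_{\xi+1}}_{\lambda_\xi}=\sigma^K_{\lambda_\xi}$.
\end{itemize}
Condition (i) holds at $0$, since either $\gamma'=\mu^N$ or $\gamma'$ is countable in $N$.
It persists at limits.

Suppose that $N_\xi$ is given. If $\eta_\xi=\mu^{N_\xi}$, first take the ultrapower by the
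distinguished measure. Now $\eta_\xi$ is below the measurable cardinal. Choose ordinals
$\alpha_n>\eta_\xi$ increasing to $\lambda_\xi$, and apply Woodin's Theorem $\omega$ times.
At step $n$ use a window tree above $\delta_{n-1}$, where $\delta_{-1}=\eta_\xi$. Take
$\mathbb A=\col(\omega,V^K_{\alpha_n})$, and let $\dot x$ name a code for $V^K_{\alpha_n}$.
Let $\delta_n$ be the least locally Woodin cardinal above $\delta_{n-1}$ in the resulting
model, and let $a_n$ be its $V_{\delta_n}$. That model has size less than $\lambda_\xi$,
and later steps do not change $a_n$. Let $N_{\xi+1}$ be the direct limit.

We verify (iii), using generics over $M$ chosen in $V$. On the one hand, a code for
$V^K_{\alpha_n}$ is generic over $L(a_n)$ for the extender algebra. So
$\alpha_n<\delta_n<\lambda_\xi$, and by Lemma \ref{generic}
$$\tr(V^K_{\alpha_n})\subseteq\tr(a_n).$$
On the other hand $a_n\in V^M_{\lambda_\xi}$, and $M$ is an extension of $K$ by a forcing
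notion in $V^K_{\lambda_\xi}$. So for large enough $\alpha<\lambda_\xi$, a code for $a_n$
is generic over $L(V^K_\alpha)$ for a forcing notion in $V^K_\alpha$. By Lemma
\ref{generic} again,
$$\tr(a_n)\subseteq\tr(V^K_\alpha).$$
These inclusions give (iii). Conditions (i) and (ii) are then clear.

Let $N^*=N_\mu$. We check that $\mu^{N^*}=\mu$. By (i), $\mu$ is an ordinal of $N^*$. Take
an elementary submodel $X$ of a large rank of $M$ which contains the construction, with
$X\cap\mu=\xi<\mu$. Then $\eta_\xi=\xi$, and $X\cap N^*$ is the range of the iteration map
from $N_\xi$ to $N^*$. This map therefore has critical point $\xi$ and sends it to $\mu$.
By (ii) we have $\xi=\mu^{N_\xi}$, and so $\mu=\mu^{N^*}$.

By (ii), $N$ and $N^*$ have the same $V_{\gamma'+1}$. By (ii) and (iii), $t^{N^*}$ agrees
with $t^K$ above $\gamma'$. Since $N$ computes $s'$ over $s$, it follows that
$t''=t\cup t^{N^*}$, and that $h''\rest(\gamma,\gamma']$ is generic over $N^*$. Both $N^*$
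and this filter belong to $M$, and $h''\rest(\gamma',\mu]$ is generic over $M$. So
$h''\rest(\gamma,\mu]$ is generic over $N^*$. Thus $N^*$ computes $s''$ over $s$.
\proofend(Lemma \ref{dovetail}, Theorem \ref{collapsing})

\section{The Choice Theorem}
\label{sec.choice}

We begin with $DC_{\omega_1}$ for reals. Suppose that $p_0=(s_0,N_0)$ forces over $L(\R)$
that $\dot R\subseteq\R^{<\omega_1}\times\R$, and that for every $b$ there is a $y$ with
$\dot R(b,y)$. We must find an extension of $p_0$ which forces that some
$f\colon\omega_1\to\R$ in $L(\R)[G]$ satisfies $\dot R(f\rest\alpha,f(\alpha))$ for all
$\alpha$.

Choose a universally Baire $F\colon\R\to\R$ as follows. Suppose that $c$ codes a stem $s$
and a countable sequence of reals $b$. If there are $y$ and $N'$ such that $(s,N')$ is a
condition forcing $\dot R(b,y)$, then $F(c)$ codes such a pair $(y,N')$. Otherwise
$F(c)=0$, which we assume is not a code. Let $N$ capture $F$, with $N_0\in\HC^N$, and put
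$p=(s_0,N)$. Let $G$ be generic over $V$ with $p\in G$.

Let $t$ and $h$ be the unions of the corresponding parts of the stems in $G$. Let $C$ be
the club of limit points of $\mathrm{dom}(t)$ in $(\gamma_0,\omega_1)$. For $\gamma\in C$
the restrictions of $t$ and $h$ form a stem $s_\gamma$ of height $\gamma$. Every condition
in $G$ of height above $\gamma_0$ has one of these stems.

By recursion on $\gamma\in C$ we define sequences $b_\gamma$ of reals, of length at most
$\gamma$. Start with the empty sequence and take unions at limit points. Given $b_\gamma$,
use the surjection $h(\gamma)$ to code the pair $(s_\gamma,b_\gamma)$ by a real $c_\gamma$,
in some fixed way. If $F(c_\gamma)$ codes a pair $(y,N')$, obtain the next sequence by
appending $y$ to $b_\gamma$. Otherwise leave $b_\gamma$ unchanged.

There are two difficulties. The function $F$ need not belong to $L(\R)$, and the conditions
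it selects might lie outside $G$. The promise made by $p$ removes both.

\begin{claim}
\label{follow}
For each $\gamma\in C$ the real $c_\gamma$ is in the domain of $F^N$. If $F(c_\gamma)$
codes $(y,N')$, then $(s_\gamma,N')\in G$.
\end{claim}

\proof Take $q=(s'',N'')\in G$ below $p$, of height above $\gamma$, and let $K$ witness
$q\leq p$. Then $\gamma$ is a limit point of $D^K$. Put $M=K[h\rest(\gamma_0,\gamma]]$.
This model contains $s_\gamma$. It is closed under $F$ and contains $F\cap M$. So the
recursion up to $\gamma$ can be carried out in $M$. Hence $c_\gamma\in M$, which proves the
first assertion.

Suppose that $F(c_\gamma)$ codes $(y,N')$. Then $N'\in\HC^M$, and $N'$ trivially computes
$s_\gamma$ over $s_\gamma$. By Lemma \ref{dovetail}, some iterate of $N'$ in $M$ computes
$s''$ over $s_\gamma$. Now $M\in\HC^{N''}$, because $K$ and $s''$ are in $\HC^{N''}$. So
this iterate witnesses $q\leq(s_\gamma,N')$. \proofend(Claim \ref{follow})

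\vspace{0.1in}
Put $f=\bigcup_{\gamma\in C}b_\gamma$. By the Claim the recursion can use the projective
function $F^N$ in place of $F$, so $f\in L(\R)[G]$. By the Claim again,
$R(f\rest\alpha,f(\alpha))$ holds for each $\alpha$ in the domain of $f$, where $R$ is the
value of $\dot R$. Suppose that this domain is countable. Then $f\in L(\R)$, and
$b_\gamma=f$ for all large $\gamma$. Pick $y$ with $R(f,y)$. Conditions in $G$ of
arbitrarily large height $\gamma$ force $\dot R(f,y)$. For such $\gamma$ we have
$F(c_\gamma)\neq0$, so $f$ is extended at stage $\gamma$, a contradiction. Thus $f$ has
length $\omega_1$.

Full $DC_{\omega_1}$ follows in the usual way. In $L(\R)[G]$ there is a definable map $e$
from $\mathrm{ON}\times\R$ onto the universe. Say that a real $y$ is a legal move after a
given sequence of choices if $e(\beta,y)$ is a permitted next choice for some $\beta$, and
let $y$ stand for the choice given by the least such $\beta$. A sequence of legal moves
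then determines a sequence of permitted choices, and the case of reals applies.

Finally force over $L(\R)[G]$ with the functions from ordinals below $\pd3$ into $\R$,
ordered by extension, and let $H$ be generic. Since $\pd3$ has cofinality greater than
$\omega_1$, descending sequences of length at most $\omega_1$ have lower bounds. By
$DC_{\omega_1}$ no new $\omega_1$-sequences of ordinals or reals are added. So
$L(\R)[G][H]$ has the same reals as $V$, and in it $\pd3$ still has cofinality greater than
$\omega_1$. All smaller ordinals have cardinality at most $\omega_1$, so $\pd3=\omega_2$
there. The reals are wellordered by $H$, and hence ZFC holds. Since $L(\R)$ is unchanged,
it satisfies AD and $\pd2<\pd3$. \proofend(Theorem \ref{choice})

\appendix
\section{Black Boxes}

We prove here the three Lemmas quoted in Section \ref{sec.collapsing}. The arguments are
standard ones, adapted to our definitions.

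\vspace{0.1in}
\noindent{\bf Proof of the Type Lemma.}\ \
Let $e\colon\sigma\to\sigma'$ be an isomorphism between traces. By symmetry it suffices to
show that $e(\xi)\geq\xi$ on each set $\tr(a)\subseteq\sigma$. Choose a real $x$ such that
each element of $\sigma'\cap u_{n+1}$ has the form $\tau^{L[x]}(u_1,\dots,u_n)$.

Let $\tau$ be an ordinal valued term of $L(a)$, with parameters from $a\cup\{a\}$ and $n$
variables for indiscernibles. The ordinals below $u_{n+1}$ are exactly the fixed points of
$j_{n+1}$. So $e(\tau(u_1,\dots,u_n))=\tau'(u_1,\dots,u_n)$ for some term $\tau'$ of
$L[x]$. Since $e$ commutes with the shifts, the same equation holds for every increasing
$n$-tuple of the $u_m$. Hence any two terms $\tau_1,\tau_2$ compare in the same way as
$\tau_1',\tau_2'$, however their arguments are interleaved.

Let $\iota\mapsto\iota'$ be the order isomorphism from the indiscernibles of $L(a)$ to
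those of $L[x]$. It fixes each $u_m$. Then
$\tau(\iota_1,\dots,\iota_n)\mapsto\tau'(\iota'_1,\dots,\iota'_n)$ is a well defined order
preserving map on all the ordinals, and it agrees with $e$ on $\tr(a)$. Such a map never
decreases an ordinal. \proofend

\vspace{0.1in}
\noindent{\bf Proof of the Branch Lemma.}\ \
Let $\T$ be a window tree on $N$ above $\eta$, with $\delta$ and $C$ as in the definition,
and let $\delta^*$ be the height of $C$. Suppose that $b\neq c$ are guided, with limit
models $M_b,M_c$ and maps $i_b,i_c$. We use the uniqueness theorem of Martin and Steel
\cite[\S2]{MS}. It says that $\delta^*$ is Woodin with respect to the subsets of $C$ in
$M_b\cap M_c$. Its proof also shows that the ordinals below $\delta^*$ which lie in the
ranges of both $i_b$ and $i_c$ are bounded in $\delta^*$.

Every subset of $C$ in $L(C)$ is definable from $C^\sharp$, and so lies in both models.
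Hence $\delta^*$ is Woodin in $L(C)$, and both models see this. By the minimality of
$\delta$ we get $\delta^*=i_b(\delta)=i_c(\delta)$, and no ordinal between $\eta$ and
$\delta^*$ is locally Woodin in $C$. So both maps send $(V^N_\delta)^\sharp$ to $C^\sharp$.
Let $X$ be the set of ordinals below $\delta^*$ definable in $L(C)$ from $C$,
indiscernibles, and members of $V^C_{\eta+1}$. Then $X$ is contained in both ranges.

Let $\beta=\sup X$. Let $Y$ be the class of sets definable in $L(C)$ from $C$,
indiscernibles, and members of $V_\beta^C$. Since $\delta^*$ is inaccessible in $L(C)$, we
have $Y\cap C=V^C_\beta$. Every element of $L(C)$ is ordinal definable from $C$ and some
$y\in C$. When the element is required to satisfy a formula with parameters in $Y$, the
least possible rank of $y$ is in $Y$, and so is below $\beta$. Thus $Y\prec L(C)$, and $Y$
collapses to $L(V^C_\beta)$ with $\beta$ Woodin. Therefore $\beta=\delta^*$, contradicting
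the boundedness above.

Now let $M$ be correct with $\T\in M$. Then $C^\sharp\in M$. Being guided is $\Sigma^1_1$
in codes for $\T$ and $C^\sharp$. So if a guided branch exists, there is one in every
generic extension of $M$ in which these are countable. By uniqueness it does not depend on
the generic, and so it belongs to $M$. \proofend

\vspace{0.1in}
\noindent{\bf Proof of the Capturing Lemma.}\ \
We quote three consequences of a proper class of Woodin cardinals, due to Martin, Steel and
Woodin; see \cite{St}. The sets of reals in $L(\R)$ are universally Baire. Universally
Baire relations have universally Baire uniformizations. Projective statements about a
universally Baire set remain true of its canonical extension after set forcing. The first
two give the first assertion of the Lemma.

If $\delta$ is Woodin then, by reflecting $V_\delta^\sharp$, the locally Woodin cardinals
contain a club in $\delta$. So some measurable cardinal $\mu$ is a limit of them. Fix a
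normal measure $U$ on $\mu$. Fix a tree $T$ which projects to the graph of $F$, and which
projects to a total function after any forcing of size at most $\mu$. Let $\theta$ be a
large inaccessible cardinal. Let $\pi\colon N\to V_\theta$ be elementary, with $N$
countable and transitive and with $z$, $U$ and $T=\pi(\bar T)$ in the range. The preimage
of $U$ is the distinguished measure of $N$.

A model which embeds elementarily into $V_\theta$ is correct. Given any attempt at an
iteration of $N$, we construct by induction elementary maps from its models into
$V_\theta$, which commute with $\pi$ and with the iteration maps. At an ultrapower by the
measure we use countable completeness, and at a limit we take the direct limit map. For a
countable window tree $\T$ we use the existence theorem of \cite[\S3]{MS}. It says that
either $\T$ has a last model which admits such a map, or else for some limit
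$\lambda\leq\mathrm{lh}(\T)$ a cofinal branch of $\T\rest\lambda$ admits one and is not a
branch chosen by $\T$. In the second case the branch is guided, so by the Branch Lemma
$\lambda=\mathrm{lh}(\T)$. It follows that $N$ is good, and that for each iteration
$i\colon N\to K$ there is an elementary $\sigma\colon K\to V_\theta$ with
$\sigma\circ i=\pi$.

Such a $\sigma$ shows that $p[i(\bar T)]\subseteq p[T]$. If $g$ is generic over $K$ for a
forcing notion of size at most $\mu^K$, then $p[i(\bar T)]$ is a total function in $K[g]$.
This function must be $F\cap K[g]$. So $F^N(x)=y$ if and only if there are an iteration
$i\colon N\to K$ and such a generic $g$ with $K[g]\models(x,y)\in p[i(\bar T)]$. The set of
codes for iterations is $\Pi^1_2$, and hence this relation is $\Sigma^1_3$ in a code for
$N$ and $\bar T$. \proofend

\end{document}
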